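\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathscr I}
\newcommand{\D}{\mathscr D}
\newcommand{\N}{\mathscr N}
\newcommand{\Q}{\mathscr Q}
\newcommand{\U}{\mathbf U}
\newcommand{\eps}{\varepsilon}

\title{Global solutions of the wave equation\\ driven by a rough fractional sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct global solutions of the nonlinear hyperbolic system
$\partial_s\partial_t y=\sigma(y)\,\partial_s\partial_t x$, where $x$ is a fractional Brownian sheet with Hurst parameters $H_1,H_2>1/4$. Smooth approximations converge without renormalisation, on every bounded region and with all moments. The threshold $1/4$ is sharp. Randomness is essential: there are deterministic rough sheets, of regularity arbitrarily close to $1/2$, for which the solution explodes although $\sigma$ is smooth and bounded.
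\end{abstract}
\tableofcontents

\section{Introduction}

In one parameter, rough path theory \cite{Lyons,Gub} solves the equation $dy=\sigma(y)\,dx$ for all times whenever $\sigma$ is smooth and bounded with its derivatives. Probability is needed only to construct the iterated integrals of $x$. For fractional Brownian motion, smooth approximation produces them when the Hurst parameter exceeds $1/4$ \cite{CQ}.

The corresponding equation in two parameters is
\begin{equation}\label{eq:wave}
\partial_s\partial_t y=\sigma_0(y)+\sigma(y)\,\partial_s\partial_t x .
\end{equation}
It is the wave equation with time $s+t$ and position $s-t$. Quer-Sardanyons and Tindel \cite{QT} solved it globally by Young integration, for H\"older exponents above $1/2$. Chouk and Gubinelli \cite{CG} introduced rough sheets with the aim of extending that result to fractional Brownian sheets with Hurst parameters below $1/2$. They integrated functions of the sheet for exponents above $1/3$. Their class of integrands is not stable under integration, and they left the equation open. Here we obtain global solutions for all Hurst parameters above $1/4$.

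Let $\square=[0,1]^2$, with the coordinatewise order, and write $[w,z]$ for the rectangle with corners $w\le z$. Let $\D$ be either $\square$ (the Goursat problem) or the triangle $\{(s,t)\in\square: s+t\ge1\}$ (the Cauchy problem). Set
\[
\I f(z)=\int_{[0,z]\cap\D}f,\qquad \|g\|_\gamma=\sup_{R\subset\square}\frac{|\delta g(R)|}{|R|^\gamma},
\]
where $|R|$ is the area of the rectangle $R$ and $\delta g(R)$ is the rectangular increment of $g$ over $R$. If $g$ vanishes on the axes, then $\|g\|_\gamma$ also controls the usual $C^\gamma$ norm. The data of the problem are given by a \emph{free wave}, that is, a deterministic function $y_0(s,t)=y_0^+(s)+y_0^-(t)$.

Let $x$ consist of $d'$ independent fractional Brownian sheets on $\R^2$ with parameters $(H_1,H_2)$. Take an even $\varphi\in C_c^\infty(-1,1)$ of integral one and put $\varphi_\eps=\eps^{-1}\varphi(\cdot/\eps)$. Define $\xi^\eps$ and the $\R^d$-valued field $y^\eps$ by
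\[
\xi^\eps=(\varphi_\eps\otimes\varphi_\eps)*\partial_s\partial_tx,\qquad
y^\eps=y_0+\I(\sigma_0(y^\eps))+\I(\sigma(y^\eps)\xi^\eps).
\]

\begin{theorem}\label{th:main}
Let $H_1,H_2\in(1/4,1)$, let $\sigma_0,\sigma\in C_b^6$, and let $y_0\in C^{1/4}(\square)$ be a free wave. There is a continuous random field $y$ on $\square$, independent of the choice of $\varphi$, with the following properties for all $p<\infty$ and $0<\gamma<H_1\wedge H_2$.
\begin{enumerate}
\item[(i)] $\E\|y-y_0\|_\gamma^p<\infty$ and $\E\|y^\eps-y\|_\gamma^p\to0$ as $\eps\to0$. For some $c>0$, almost surely $\|y^\eps-y\|_\infty=O(\eps^c)$ along $\eps=2^{-k}$.
\item[(ii)] The field $y$ solves \eqref{eq:wave} in the Stratonovich sense:
\[
y=y_0+\I(\sigma_0(y))+\lim_{\eps\to0}\I(\sigma(y)\xi^\eps)\qquad\text{in }L^p(\Omega;C(\square)).
\]
\item[(iii)] The map $y_0\mapsto y$ is continuous from $C^{1/4}$ to $L^p(\Omega;C(\square))$.
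\end{enumerate}
\end{theorem}

There is no smallness assumption. A square of side $T$ is reduced to $\square$ by translation and scaling, which multiply $\sigma$ by $T^{H_1+H_2}$ and $\sigma_0$ by $T^2$. The theorem therefore gives a solution on the whole quadrant for the Goursat problem, and for all times for the Cauchy problem. Convergence fails in general when $H_1\wedge H_2\le1/4$ (Proposition~\ref{pr:quarter}). Uniqueness is meant as uniqueness of the limit. We do not claim it among all continuous fields satisfying (ii).

One might expect Theorem~\ref{th:main} to follow from a deterministic bound on $y$ in terms of the iterated integrals of $x$, as in one parameter. Our second result shows that no such bound exists below regularity $1/2$.

\begin{theorem}\label{th:blow}
Let $\alpha,\beta>1/4$ and $\alpha+\beta<1$. There are $\sigma\in C_b^\infty$, a Lipschitz free wave $y_0$, and a sheet
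\[
x(s,t)=\sum_j\lambda_j\,a_j(s)\,b_j(t),\qquad \lambda_j\in\R^3,\quad\sum_j|\lambda_j|<\infty,
\]
with the following properties. Each $a_j$ and $b_j$ is Lipschitz, and the series is locally finite on $\square\setminus\{(1,1)\}$. For every $k$, uniformly in the indices,
\begin{equation}\label{eq:iter}
\Big|\int_{s<s_1<\dots<s_k<s'}da_{j_1}(s_1)\cdots da_{j_k}(s_k)\Big|\le C_k|s'-s|^{k\alpha},
\end{equation}
and the $b_j$ satisfy the same bounds with exponent $\beta$. Nevertheless, the classical solution of the Goursat problem for \eqref{eq:wave} with $\sigma_0=0$ is unbounded near $(1,1)$.
\end{theorem}

By multilinearity, each two-parameter iterated integral of this sheet is an absolutely convergent series of products of one-parameter iterated integrals. Thus $x$ is a geometric rough sheet however many such integrals are included in the definition.

\medskip
For the Brownian sheet, \eqref{eq:wave} is classically solved by martingale methods \cite{Hajek,Walsh}. These extend to noises that are white in time and rough in space \cite{LHW}. Additive fractional sheets are treated in \cite{BHR}. For Stratonovich wave equations in which the noise multiplies the solution linearly, see \cite{CDST} and \cite{Chen}; the latter lists rough noises among its open questions. Chapouto, Li and Oh \cite{CLO} recently proved pathwise local well-posedness for nonlinear wave equations with a linear noise coefficient and temporal Hurst parameter at least $1/2$. Cass, Crisan, Iannucci and Turner \cite{CCIT} solve the signature kernel and Schwinger--Dyson equations, which are driven by one-parameter rough paths. None of these works covers a nonlinear coefficient in front of a fractional sheet rougher than the Brownian one. Our sheet, like that of \cite{CG}, is fractional in the variables $s,t$; we do not treat noises that are fractional in time and position.

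The two theorems come from the same count. Suppose that $y$ varies by order one over distances of order $\ell$. A strip of width $\ell$ contains $1/\ell$ squares of side $\ell$, and each contributes about $\ell^{H_1+H_2}$ to the increment of $y$ across the strip. If these contributions add coherently, the total $\ell^{H_1+H_2-1}$ is large when $H_1+H_2<1$. Faster oscillations then appear, and this leads to Theorem~\ref{th:blow}. If the signs are random, the total is $\ell^{H_1+H_2-1/2}$, which is small.

To prove this cancellation we split the noise into independent pieces supported on rectangles of all dyadic shapes. We remove one piece and expand the solution to second order in it. This gives martingale differences, a covariance term and a remainder. The remainder is again an integral against the rough noise, so we remove a much smaller piece and repeat. The same three types of integrand recur at every step, and all of them are bounded by a single continuity argument. Gaussianity is not used in this part.

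Several ingredients are borrowed. Finite range decompositions come from renormalisation group theory \cite{BGM}, and removing one variable is the cavity method. Separating a martingale from its compensator is the principle of stochastic sewing \cite{Le}. The self-improving remainder bound is in the spirit of Davie \cite{Davie}. Cutting a light cone into rectangles appears in \cite{QT}, and adjoining a rescaled difference to an equation goes back to \cite{Lyons}.

\medskip\noindent\textbf{Plan.}
Sections~\ref{sec:one} and~\ref{sec:two} contain deterministic estimates in one and two dimensions. Section~\ref{sec:apriori} proves the a priori bound and deduces stability. Section~\ref{sec:fbs} applies these results to the fractional Brownian sheet. Section~\ref{sec:blow} proves Theorem~\ref{th:blow}.

\section{A cancellation in one dimension}\label{sec:one}

The correlation $h\mapsto\int f(s)g(s-h)\,ds$ of two $1/4$-H\"older functions is $1/2$-H\"older. We need the following form of this fact. The proof is Marchaud's classical argument on second differences.

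\begin{lemma}\label{le:one}
Let $I$ be a compact interval, $0<\rho\le|I|$ and $a\in\R$. Let $F$ be continuous on $\{(s,s'):s\in I,\ s'\ge a,\ 0\le s-s'\le\rho\}$. Suppose that $|F|\le M$ and that
\[
|F(s+h,s-h)-F(s+h,s)-F(s,s-h)+F(s,s)|\le M(h/\rho)^{1/2}
\]
whenever the four points lie in this set. Then $\Psi(h)=\int_IF(s,s-h)1_{\{s-h\ge a\}}\,ds$ satisfies
\[
|\Psi(h)-\Psi(0)|\le CM|I|(h/\rho)^{1/2},\qquad 0\le h\le\rho .
\]
\end{lemma}

\begin{proof}
Extend $F$ by zero and let $0<h\le\rho/2$. A translation shows that $\Psi(2h)-2\Psi(h)+\Psi(0)$ is the integral over $s\in\R$ of the displayed difference. The four points lie all inside or all outside the domain, unless $s$ is within $h$ of $a$ or of an endpoint of $I$. Hence $g=\Psi-\Psi(0)$ satisfies
\[
|g(2h)-2g(h)|\le M|I|(h/\rho)^{1/2}+CMh\le CM|I|(h/\rho)^{1/2}.
\]
For $0<h\le\rho$, choose $J\ge0$ with $\rho/2<2^Jh\le\rho$. Iteration gives
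\[
|g(h)|\le2^{-J}|g(2^Jh)|+CM|I|\sum_{0\le j<J}2^{-j}(2^jh/\rho)^{1/2}\le CM|I|(h/\rho)^{1/2}.\qedhere
\]
\end{proof}

\section{Increments in two dimensions}\label{sec:two}

\subsection{Norms at a given scale}

Fix $\ell\in(0,1/2]$. For a rectangle $R$ with sides $r_1,r_2\le1$ put
\[
m(R)=(|R|/\ell)^{1/4},\qquad \rho_i(R)=\ell\wedge r_i,\qquad \omega(R)=|R|\,(\rho_1(R)\rho_2(R))^{-1/2}.
\]
These quantities increase with $R$.

\begin{lemma}\label{le:omega}
If $|R|\le\ell$, then $\omega(R)\le m(R)^2$.
\end{lemma}
\begin{proof}
The claim is that $\rho_1\rho_2\ge\ell|R|$. The left side equals $|R|$, $\ell r_1$, $\ell r_2$ or $\ell^2$, and each of these is at least $\ell|R|$.
\end{proof}

Let $g$ be a function of $z=(s,t)$, or of $z$ and $w=(s',t')$, defined on some set. Given $\rho=(\rho_1,\rho_2)$, attach the length $\rho_1$ to the variables $s,s'$ and the length $\rho_2$ to $t,t'$. Consider all iterated differences of $g$ in distinct variables whose evaluation points lie in the set and whose steps are at most the attached lengths. Divide each difference by $\prod(\text{step}/\text{length})^{1/4}$. Let $\N'_\rho(g)$ be the supremum of the absolute values of these quotients, and let $\N_\rho(g)=\N_\rho'(g)+\sup|g|$.

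These norms do not increase when $\rho$ decreases. The Leibniz rule for differences gives $\N_\rho(fg)\le C\N_\rho(f)\N_\rho(g)$. For functions of $z$ alone we also have
\begin{equation}\label{eq:comp}
\N_\rho(F(g))\le C\|F\|_{C^2}(1+\N'_\rho(g))^2,
\end{equation}
where the norm of $F$ is taken on a convex set containing the range of $g$. To see this, compose $F$ with the bilinear interpolation of four values of $g$ and differentiate.

\begin{definition}\label{de:reg}
A function $f(z)$ is $(R,M)$-regular if $\N_{\rho(R)}(f)\le M$ on $R$. Given $L=(L_1,L_2)$, a kernel $K(z,w)$ is $(R,L,M)$-regular if, for every rectangle $R'\subset R$ and with $\rho=\rho(R')$,
\[
\N_\rho(K)\le M\prod_{i=1,2}\Big(1\vee\frac{L_i}{\rho_i}\Big)^{1/4}
\quad\text{on }\{z\in R',\ w\in\square,\ 0\le z_i-w_i\le L_i\vee\rho_i\}.
\]
\end{definition}

\subsection{Sums over cells}

A \emph{block} is either $[0,1]$ or an interval $[k2^{-j-1},k2^{-j-1}+2^{-j}]$ that meets $(0,1)$, with $j\ge1$ and $k\in\mathbb Z$. A \emph{cell} $Q$ is a product of two blocks. Its \emph{scale} is the pair $L=(L_1,L_2)$ of its side lengths. We write $|L|=L_1L_2$, and $\Q_L$ for the set of cells of scale $L$.

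The parities of the indices $k$ split $\Q_L$ into at most four \emph{classes}. Each class is a grid of cells with disjoint interiors. We shall use that $\#\Q_L\le9/|L|$ and that $\sum_L|L|^a<\infty$ for every $a>0$. In particular $\sum_Q|Q|^2<\infty$. A \emph{dyadic rectangle} is a product of two dyadic subintervals of $[0,1]$.

\begin{proposition}\label{pr:sums}
Let $R$ be a dyadic rectangle, $L$ a scale, $\nu>0$ and $\Lambda=\log_2(2/|L|)$.
\begin{enumerate}
\item[(i)] For $Q\in\Q_L$ let $g_Q$ be supported in $Q$, with $|g_Q|\le\nu|L|^{-3/4}$ and with zero integral in direction $i$ whenever $L_i<1$. If $f$ is $(R,M)$-regular, then
\[
\sum_{Q\in\Q_L}\Big|\int_{R\cap\D}f\,g_Q\Big|^2\le CM^2\nu^2\Lambda^2\,\omega(R).
\]
\item[(ii)] Let $c$ be supported in $[0,L_1]\times[0,L_2]$, with $|c|\le\nu^2|L|^{-3/2}$ and with zero integral in direction $i$ whenever $L_i<1$. If $K$ is $(R,L,M)$-regular, then
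\[
\Big|\int_{R\cap\D}dz\int_{[0,z]\cap\D}dw\,K(z,w)\,c(z-w)\Big|\le CM\nu^2\Lambda\,\omega(R).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: rectangles.} Let $R\subset\D$ be any rectangle and put $\rho=\rho(R)$. We prove both bounds without the factors $\Lambda$.

For (i), suppose that $L_i<\rho_i$ and that the $i$th side of $Q$ lies in the $i$th side of $R$. We may then replace $f$ by its increment in direction $i$ from the edge of $Q$. Hence $|\int_Rfg_Q|$ is at most $M\nu|L|^{-3/4}$ times one factor for each direction. This factor is $L_i(L_i/\rho_i)^{1/4}$ in the case just described. Otherwise it is the length of the intersection of the two sides.

Sum the squares of these factors over the blocks in direction $i$. If $L_i<\rho_i$, the sum is at most $Cr_iL_i(L_i/\rho_i)^{1/2}+CL_i^2$. If $L_i\ge\rho_i$, it is at most $2r_iL_i$. Both are bounded by $CL_i^{3/2}r_i\rho_i^{-1/2}$, which gives (i).

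For (ii), note that $\int|c|\le\nu^2|L|^{-1/2}$. It suffices to bound the integral by $CM\int|c|$ times a factor $r_i(L_i/\rho_i)^{1/2}$ for each direction. In a direction with $L_i\ge\rho_i$, this factor follows from Definition~\ref{de:reg} by taking absolute values. If $L_1<\rho_1$, fix $t,t'$. The condition $w\in\D$ then reads $s'\ge a$ for some $a\ge0$. Since $\int c(h,t-t')\,dh=0$, we may replace the integral $\Psi(h)$ over $s$ by $\Psi(h)-\Psi(0)$, and Lemma~\ref{le:one} supplies the factor. By symmetry, this settles all cases except the one where $L_i<\rho_i$ for both $i$.

In that case let $(a_1,a_2)$ be the lower left corner of $R$. Split the range of $w$ into
\[
\{s'\ge a_1,\ t'\ge a_2\},\qquad \D\cap\{s'<a_1\},\qquad\D\cap\{s'\ge a_1,\ t'<a_2\}.
\]
On the first set, apply Lemma~\ref{le:one} in $(s,s')$ to $K$ and to its mixed differences in $(t,t')$. Then apply the lemma in $(t,t')$ to the result. On the second set, $s$ is confined to an interval of length $L_1\le r_1(L_1/\rho_1)^{1/2}$, so it is enough to fix $s,s'$ and apply the lemma in $(t,t')$. The third set is treated like the second, with the directions exchanged.

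If $r_i\le L_i$ for both $i$, no cancellation has been used. The bounds then hold, for any $R\subset\square$, with $z$ restricted to any measurable subset of $R$.

\emph{Step 2: triangles.} Let $R$ be dyadic and $r=r_1\wedge r_2$. Up to a null set, $R\cap\D$ consists of at most one rectangle and at most one triangle. The triangle is the upper right half of a square of side $r$ contained in $R$.

Let $k_0\ge0$ be minimal with $2^{-k_0}r\le L_1\wedge L_2$, so that $k_0\le\Lambda$. Repeated halving cuts the triangle into $k_0+1$ families. For $1\le k\le k_0$ there is a family of $2^{k-1}$ squares of side $2^{-k}r$. The last family consists of $2^{k_0}$ triangles of side $2^{-k_0}r$. Step 1 applies to every piece; for the small triangles we use its last paragraph and the enclosing squares.

A square of side $r'$ has $\omega=r'(1\vee r'/\ell)$, so in each family the values of $\omega$ add up to at most $\omega(R)$. This proves (ii). Within a family, the projections of the pieces on either axis have disjoint interiors. By the choice of $k_0$, a cell therefore meets at most two of them in positive area. The Cauchy--Schwarz inequality now gives (i).
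\end{proof}

\section{Analysis of the equation}\label{sec:apriori}

\subsection{Admissible noises}

In this section we study
\begin{equation}\label{eq:int}
y=y_0+\I(\sigma(y)\xi)
\end{equation}
for bounded measurable $\xi$. Picard iteration gives a unique continuous solution, and $y(z)$ is a measurable function of the restriction of $\xi$ to $[0,z]$. We call this property \emph{causality}.

\begin{hypothesis}\label{hy}
The noise is a sum $\xi=\sum_Q\xi_Q$ over the cells of finitely many scales. The $\xi_Q$ are independent vector-valued random fields, continuous on $Q$ and zero outside $Q$, with the following properties.
\begin{enumerate}
\item[(a)] $\|\sup|\xi_Q|\,\|_{L^p(\Omega)}\le A_p|Q|^{H-1}$ for every $p\ge1$.
\item[(b)] If $Q\in\Q_L$ and $Q\ne\square$, then $\xi_Q$ and $-\xi_Q$ have the same law, and $\xi_Q$ has zero integral in direction $i$ whenever $L_i<1$.
\item[(c)] Put $c_Q(z,w)=\E[\xi_Q(z)\otimes\xi_Q(w)]$. For $L\neq(1,1)$ and $w\le z$ in $\square$, the sum $\sum_{Q\in\Q_L}c_Q(z,w)$ is a function $c_L(z-w)$ of the difference. As a function on $[0,L_1]\times[0,L_2]$, $c_L$ has zero integral in direction $i$ whenever $L_i<1$.
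\end{enumerate}
\end{hypothesis}

We call such a noise \emph{$H$-admissible}. A drift is included in \eqref{eq:int} by giving $\xi_\square$ an extra component equal to $1$.

\begin{theorem}\label{th:apriori}
Let $\xi$ be $H$-admissible with $1/4<H<1$. Suppose that $\|\sigma\|_{C_b^5}$ and the $1/4$-H\"older seminorm of the free wave $y_0$ are at most $A_0$. Then
\[
\E\|y-y_0\|_\gamma^p\le C\qquad\text{for all }0<\gamma<H,\ p<\infty .
\]
The constant depends only on $H,\gamma,p$, the dimensions and the numbers $A_0,(A_q)_{q\ge1}$. It does not depend on the number of scales in $\xi$.
\end{theorem}

Put $\eta=(H-1/4)/10$ and fix a small $\ell$. In the proof, $C$ and the constants in $O(\cdot)$ depend only on the quantities listed in the theorem, and never on $\ell$. We work on the event that
\begin{equation}\label{eq:G1}
\sup|\xi_Q|\le(\ell\wedge|Q|)^{-\eta}\,|Q|^{10\eta-3/4}\qquad\text{for all cells }Q.
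\end{equation}
Since $\ell\wedge|Q|\le(\ell|Q|)^{1/2}$, Markov's inequality shows that \eqref{eq:G1} fails with probability at most $C_n\ell^n$, for every $n$. When it holds and $|Q|\le\ell$, we have $|\xi_Q|\le|Q|^{9\eta-3/4}$. Consequently
\begin{equation}\label{eq:L1}
\int_R|\xi_Q|\le|Q|^\eta\,m(R\cap Q)\qquad\text{for every rectangle }R .
\end{equation}

\subsection{Removing cells}

A \emph{chain} is a set $S=\{Q_1,\dots,Q_n\}$, possibly empty, of cells occurring in $\xi$, such that
\[
|Q_1|\le\ell,\qquad|Q_{k+1}|\le|Q_k|^{1+\eta}.
\]
Every subset of a chain is a chain. Let $\xi^S=\xi-\sum_{Q\in S}\xi_Q$, and let $y^S$ solve \eqref{eq:int} with this noise. With $\Sigma=(\sigma,\sigma')$, set
\[
U^S=\I(\sigma'(y^S)\xi^S),\qquad V^S=(y^S-y_0,U^S)=\I(\Sigma(y^S)\xi^S),
\]
\[
G^S(z,w)=\big(\mathrm{Id}+\delta U^S([w,z])\big)\,\sigma(y^S(w)).
\]
Here $U^S$ is matrix valued. Let $\Pi_S$ be the set of points of $\square$ that are $\le$ the upper right corner of every cell of $S$. Put $\Pi_S^\tau=\Pi_S\cap\{s\le\tau\}$. Both sets are rectangles with a corner at the origin.

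For $S\ne\emptyset$, let $P$ be the smallest cell of $S$ and put $S'=S\setminus\{P\}$ and $\mu=m(P)\le1$. Define
\[
Z^S=\I(\sigma(y^S)\xi_P),\qquad B^S=\I(\sigma'(y^S)Z^S\xi_P),
\]
and $f^S=(f_1^S,f_2^S)$, where
\[
f_1^S=\frac{\Sigma(y^{S'})-\Sigma(y^S)}{\mu},\qquad
f_2^S=\frac{\sigma(y^{S'})-\sigma(y^S)-\sigma'(y^S)Z^S}{\mu^2}.
\]
By causality, $y^{S'}-y^S$, $Z^S$ and $f^S$ vanish on $\Pi_S\setminus P$. For $S=\emptyset$ put $P=\square$, $\mu=1$ and $f^\emptyset=\Sigma(y)$. The quantity to be controlled is
\begin{equation}\label{eq:X}
X(\tau)=\max_S\ \sup_{\substack{R\subset P\cap\Pi_S^\tau\\0<|R|\le\ell}}\ \frac1{|R|^\eta m(R)}\Big|\int_{R\cap\D}f^S\xi^S\Big|,
\end{equation}
with $X(0)=0$.

\begin{lemma}\label{le:remove}
Assume \eqref{eq:G1} and $X(\tau)\le1$. For every chain $S$,
\begin{equation}\label{eq:V}
|\delta V^S(R)|\le Cm(R)\qquad\text{if }R\subset\Pi_S^\tau,\ |R|\le\ell .
\end{equation}
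If $S\ne\emptyset$, then for every rectangle $R\subset\Pi_S^\tau$,
\begin{equation}\label{eq:first}
|\delta Z^S(R)|\le Cm(R\cap P),\qquad
\big|\delta\big(V^{S'}-V^S-\I(\Sigma(y^S)\xi_P)\big)(R)\big|\le C\mu\,m(R\cap P).
\end{equation}
Moreover, on $\Pi_S^\tau$ we have $|y^{S'}-y^S|\le C\mu$, $|B^S|\le C\mu^2$, and
\begin{equation}\label{eq:second}
y^{S'}(z)=y^S(z)+\int_{[0,z]\cap\D}G^S(z,w)\xi_P(w)\,dw+B^S(z)+O(\mu^3).
\end{equation}
\end{lemma}

\begin{proof}
For $S\neq\emptyset$ we have $V^{S'}-V^S=\I(\Sigma(y^{S'})\xi_P)+\mu\,\I(f_1^S\xi^S)$. By \eqref{eq:L1} and $X(\tau)\le1$,
\[
|\delta(V^{S'}-V^S)(R)|\le C|P|^\eta m(R\cap P),\qquad R\subset\Pi_S^\tau .
\]
Add this estimate over the initial segments of $S$, and use $X(\tau)\le1$ for the empty chain. Since $\sum_k|Q_k|^\eta\le\sum_{k\ge0}2^{-\eta(1+\eta)^k}\le C$, we obtain \eqref{eq:V} with a constant independent of the length of the chain.

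The same estimate with $R=[0,z]$ gives $|y^{S'}-y^S|\le C\mu$, so $|f_1^S|\le C$. Now \eqref{eq:first} follows from \eqref{eq:L1}, the bound $X(\tau)\le1$ and the identity
\[
V^{S'}-V^S-\I(\Sigma(y^S)\xi_P)=\mu\,\I\big(f_1^S(\xi^S+\xi_P)\big).
\]
In particular $|B^S|\le C\mu^2$ and $|y^{S'}-y^S-Z^S|\le C\mu^2$. Hence $|f_2^S|\le C$. Finally,
\[
y^{S'}-y^S=Z^S+\I(\sigma'(y^S)Z^S\xi^S)+B^S+\mu^2\I\big(f_2^S(\xi^S+\xi_P)\big).
\]
By Fubini's theorem, the first two terms add up to the integral in \eqref{eq:second}. The last term is $O(\mu^3)$, again by \eqref{eq:L1} and $X(\tau)\le1$.
\end{proof}

\subsection{The integral against one cell}

A \emph{test} is a triple $(S,R,L)$, where $S$ is a chain, $R\subset P\cap\Pi_S$ is a dyadic rectangle with $|R|\le\ell$, and $L$ is a scale of $\xi$ with $|L|\le|R|^{1+\eta}$. Fix a test and write $f=f^S$. Note that
\[
|R|^{1/4}\le m(R)\le\mu\le1 .
\]

We first express $f$ as a smooth function of normalised variables. For $S\ne\emptyset$ put
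\[
Y=(y^S,u,v),\qquad u=\frac{Z^S}{\mu},\qquad v=\frac{y^{S'}-y^S-Z^S}{\mu^2},
\]
\[
\U(z,w)=\mu^{-1}\big(\delta U^S([w,z]),\,\delta U^{S'}([w,z])\big),\qquad
\Gamma=\big(\mu G^S,\ 0,\ \mu^{-1}(G^{S'}-G^S)\big).
\]
For $S=\emptyset$, keep only the first entry of each vector, here and below.

Since $y^{S'}=y^S+\mu u+\mu^2v$, we have $f=F(Y)$ for a deterministic function $F$. By Taylor's formula with integral remainder and $\sigma\in C_b^5$, the function $F$ is bounded in $C^3$ on every set $\{|u|+|v|\le C\}$, uniformly in $\mu\le1$. Define
\[
K(z,w)=F'(Y(z))\,\Gamma(z,w).
\]
The part of $\mu^{-1}(G^{S'}-G^S)$ not involving $\U$ is a component of $f_1^S(w)$. Therefore
\begin{equation}\label{eq:Phi}
K(z,w)=\Phi\big(Y(z),Y(w),\U(z,w)\big),
\end{equation}
where each entry of $\Phi$ is a finite sum of terms $a(Y(z))\,b(Y(w))$, some of them multiplied by an entry of $\U$. The functions $a,b$ are bounded in $C^2$ on the same sets, uniformly in $\mu$.

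\begin{lemma}\label{le:reg}
Assume \eqref{eq:G1}, $X(\tau)\le1$ and $R\subset\Pi_S^\tau$. Then $f$ is $(R,C)$-regular and $K$ is $(R,L,C)$-regular.
\end{lemma}

\begin{proof}
Let $R'\subset R$ and $\rho=\rho(R')$. For $h\le\ell$, the strip $[s,s+h]\times[0,t]$ has area at most $\ell$. So \eqref{eq:V} and the assumption on $y_0$ give $|y^S(s+h,t)-y^S(s,t)|\le C(h/\ell)^{1/4}$ on $\Pi^\tau_S$. The same holds in the other direction. Using \eqref{eq:V} for the mixed differences as well, we get $\N_\rho'(y^S)\le C$.

The fields $u,v$ vanish on the axes. By \eqref{eq:first}, their increments over any $\tilde R\subset\Pi^\tau_S$ are at most $C(|\tilde R\cap P|/|P|)^{1/4}$. As $\rho_i$ is at most the $i$th side of $P$, this gives $\N_\rho(u)+\N_\rho(v)\le C$ on all of $\Pi_S^\tau$. By \eqref{eq:comp}, the norms $\N_\rho$ of $F(Y)$, $a(Y)$ and $b(Y)$ are bounded there.

It remains to estimate $\U$. On the set in Definition~\ref{de:reg}, the rectangle $[w,z]$ has sides at most $L_i\vee\rho_i$, and hence area at most $\ell$. A difference in $s$ or in $s'$ replaces its first side by an interval whose length is the step. A difference in both $s$ and $s'$ gives zero. The second direction is the same. Since $\mu\ell^{1/4}\ge|R|^{1/4}\ge(\rho_1\rho_2)^{1/4}$, estimate \eqref{eq:V} yields
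\[
\N_\rho(\U)\le C\prod_i(1\vee L_i/\rho_i)^{1/4}.
\]
The product rule completes the proof.
\end{proof}

Now let $Q\in\Q_L$. Both $S\cup\{Q\}$ and $S'\cup\{Q\}$ are chains with smallest cell $Q$. A superscript $\circ$ means that a quantity is computed with $\xi_Q$ replaced by zero. For example, $(y^S)^\circ=y^{S\cup\{Q\}}$. For every realisation of the noise define
\begin{align*}
Y_{(1)}(z)&=\mu^{-1}\int_{[0,z]\cap\D}\Gamma^\circ(z,w)\xi_Q(w)\,dw,\\
Y_{(2)}&=\big(B^{S\cup\{Q\}},\ 0,\ \mu^{-2}(B^{S'\cup\{Q\}}-B^{S\cup\{Q\}})\big),\\
\U_{(1)}(z,w)&=\mu^{-1}\int_{[w,z]\cap\D}\big(\sigma'((y^S)^\circ),\,\sigma'((y^{S'})^\circ)\big)\xi_Q,\\
f_{(2)}&=F'(Y^\circ)Y_{(2)}+\tfrac12F''(Y^\circ)(Y_{(1)},Y_{(1)}),\\
K_{(1)}(z,w)&=\Phi'\big(Y^\circ(z),Y^\circ(w),\U^\circ(z,w)\big)\big(Y_{(1)}(z),Y_{(1)}(w),\U_{(1)}(z,w)\big).
\end{align*}
A term with subscript $(j)$ is homogeneous of degree $j$ in $\xi_Q$. For kernels $k,g$ write, with the evident contraction of indices,
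\[
\langle k,g\rangle=\mu^{-1}\int_{R\cap\D}dz\int_{[0,z]\cap\D}dw\,k(z,w)\,g(z,w).
\]
Let $\Delta_Q=\{(z,w):z\in R\cap Q,\ w\in Q\cap[0,z]\}$, and set
\begin{align*}
\mathsf o_Q&=\int_{R\cap\D}(f^\circ+f_{(2)})\,\xi_Q-\langle K_{(1)},c_Q\rangle,\\
\mathsf e_Q&=\langle K^\circ,\xi_Q\otimes\xi_Q-c_Q\rangle\ 1\{\textstyle\sup_{\Delta_Q}|K^\circ|\le|L|^{-\eta}\}.
\end{align*}
Thus $\mathsf o_Q$ is odd in $\xi_Q$, and $\mathsf e_Q$ has mean zero given all the other cells.

To measure these terms put
\[
q=(|L|/|R|)^{1/4}\le1,\qquad\nu=|L|^{9\eta},\qquad\pi_Q=|Q\cap R|\,|L|^{-3/4}q .
\]
Since $\sum_{Q\in\Q_L}|Q\cap R|\le4|R|$ and $|R|^{1/4}\le m(R)$,
\begin{equation}\label{eq:pi}
\sum_{Q\in\Q_L}\pi_Q^2\le4m(R)^2,\qquad\sum_{Q\in\Q_L}\pi_Q\,q^2\le4m(R).
\end{equation}
If $g$ is supported in $Q\times Q$, then $\mu\ge|R|^{1/4}$ gives
\begin{equation}\label{eq:bracket}
|\langle k,g\rangle|\le C\pi_Q|L|^{3/2}\sup_{\Delta_Q}|k|\,\sup|g| .
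\end{equation}

\begin{lemma}\label{le:cell}
Assume \eqref{eq:G1}, $X(\tau)\le1$ and $R\subset\Pi_S^\tau$. If $\ell$ is small enough, then
\begin{equation}\label{eq:cell}
\int_{R\cap\D}f\xi_Q=\mathsf o_Q+\mathsf e_Q+\langle K,c_Q\rangle+O(\nu\pi_Qq^2),
\qquad|\mathsf o_Q|\le\Big|\int_{R\cap\D}f\xi_Q\Big|+C\nu\pi_Q .
\end{equation}
\end{lemma}

\begin{proof}
All the points involved lie in $\Pi^\tau_{S\cup\{Q\}}$, and $m(Q)=q\,m(R)\le q\mu$. Apply Lemma~\ref{le:remove} to the chains $S\cup\{Q\}$ and $S'\cup\{Q\}$. For $T=S,S'$ it gives $|y^T-(y^T)^\circ|\le Cq\mu$. Hence $|(y^{S'})^\circ-(y^S)^\circ|\le C\mu$. By \eqref{eq:V}, $|\U^\circ|\le Cq$ on $\Delta_Q$. It follows that $|\Gamma^\circ(z,w)|\le C$ whenever $w\le z$ both lie in $Q\cap\Pi_S^\tau$. Consequently
\[
|Y_{(1)}|+|\U_{(1)}|\le Cq,\qquad|Y_{(2)}|\le Cq^2 .
\]
The dependence of $Z^S$ on $\xi_Q$ is negligible. Indeed, $y^S-(y^S)^\circ$ vanishes on $\Pi_{S\cup\{Q\}}\setminus Q$, so
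\[
|Z^S-(Z^S)^\circ|\le Cq\mu\,|Q|\,|P|^{-3/4}\le C\mu^2q^5 .
\]
The remainders in \eqref{eq:second} for the two longer chains are $O(q^3\mu^3)$. They are still $O(q^3)$ after division by $\mu^2$. Using also \eqref{eq:first} for these chains, we obtain
\[
Y=Y^\circ+Y_{(1)}+Y_{(2)}+O(q^3),\qquad\U=\U^\circ+\U_{(1)}+O(q^2).
\]
In particular $u^\circ$ and $v^\circ$ are bounded, so Taylor's formula applies to $F$ and to $\Phi$ with uniform constants. On $\Delta_Q$ it gives
\begin{gather*}
f(z)=f^\circ(z)+\mu^{-1}\int_{[0,z]\cap\D}K^\circ(z,w')\xi_Q(w')\,dw'+f_{(2)}(z)+O(q^3),\\
K=K^\circ+K_{(1)}+O(q^2),
\end{gather*}
together with $|f-f^\circ|+|K_{(1)}|\le Cq$, $|f_{(2)}|\le Cq^2$ and $|K^\circ|\le C$. For small $\ell$, the indicator in $\mathsf e_Q$ is therefore equal to one.

Integrate the expansion of $f$ against $\xi_Q$. Add and subtract $\langle K^\circ,c_Q\rangle$, and insert the expansion of $K$ in the added term. Both claims now follow from \eqref{eq:bracket} and the bounds $|\xi_Q|\le\nu|L|^{-3/4}$ and $|c_Q|\le C\nu^2|L|^{-3/2}$.
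\end{proof}

\subsection{Martingale estimates}

\begin{lemma}\label{le:event}
There is an event $\Omega_\ell$, with $\PP(\Omega_\ell^c)\le C_n\ell^n$ for every $n$, on which \eqref{eq:G1} holds and the following is true. For every test $(S,R,L)$ and every class $\mathscr C\subset\Q_L$,
\begin{gather}
\Big|\sum_{Q\in\mathscr C}\mathsf e_Q\Big|\le|L|^{7\eta}m(R),\label{eq:G2}\\
\sum_{Q\in\mathscr C}|\mathsf o_Q|^2\le|L|^{16\eta}m(R)^2\quad\Longrightarrow\quad\Big|\sum_{Q\in\mathscr C}\mathsf o_Q\Big|\le|L|^{7\eta}m(R).\label{eq:G3}
\end{gather}
\end{lemma}

\begin{proof}
Fix a test and a class, and order the class lexicographically. If $Q'$ comes after $Q$, then $Q'\cap[0,z]$ is a null set for every $z\in Q$. By causality, $\mathsf o_Q$ and $\mathsf e_Q$ do not depend on $\xi_{Q'}$. They are therefore adapted to the filtration that first reveals all cells outside $\mathscr C$ and then reveals the cells of $\mathscr C$ in order.

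The $\mathsf e_Q$ are martingale differences. By \eqref{eq:bracket} and Hypothesis~\ref{hy}(a), $\|\mathsf e_Q\|_{L^p}\le C_p|L|^{19\eta}\pi_Q$. Burkholder's inequality and \eqref{eq:pi} give $\|\sum\mathsf e_Q\|_{L^p}\le C_p|L|^{19\eta}m(R)$. So \eqref{eq:G2} fails with probability at most $C_n|L|^n$, for every $n$.

For \eqref{eq:G3} we use the standard argument for conditionally symmetric variables \cite{dlP}. Consider one scalar component of $\mathsf o_Q$. Given the past, the expectation of $\exp(\lambda\mathsf o_Q-\lambda^2\mathsf o_Q^2/2)$ equals that of $\cosh(\lambda\mathsf o_Q)\exp(-\lambda^2\mathsf o_Q^2/2)$, which is at most one. Taking the product over $Q$ and optimising in $\lambda$ gives
\[
\PP\Big(\Big|\sum\mathsf o_Q\Big|>a,\ \sum\mathsf o_Q^2\le b\Big)\le2e^{-a^2/2b}.
\]
So \eqref{eq:G3} fails with probability at most $C\exp(-|L|^{-2\eta}/C)$.

It remains to count the tests with a given $L$. There are at most $C|L|^{-2}$ dyadic rectangles of area at least $|L|$. The chain of such a test has $|P|\ge|L|$, and therefore
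\[
\prod_{Q\in S}|Q|\ge|L|^{\sum_{k\ge0}(1+\eta)^{-k}}=|L|^{1+1/\eta}.
\]
On the other hand,
\[
\sum_S\prod_{Q\in S}|Q|^2\le\prod_Q(1+|Q|^2)\le C.
\]
So there are at most $C|L|^{-2-2/\eta}$ such chains. The number of tests is thus polynomial in $1/|L|$. A union bound over the scales with $|L|\le\ell$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th:apriori}}

\paragraph{Step 1: self-improvement.}
We show that on $\Omega_\ell$, for small $\ell$, the bound $X(\tau)\le1$ implies $X(\tau)\le1/2$. Let $S$ and $R$ be as in \eqref{eq:X}, and assume first that $R$ is dyadic. We split $\xi^S$ according to the areas of its cells.

For the cells with $|Q|>|R|^{1+\eta}$, we use only $|f^S|\le C$ and \eqref{eq:G1}. Their total contribution to $\int_{R\cap\D}f^S\xi^S$ is at most
\[
C|R|\,|R|^{(1+\eta)(8\eta-3/4)}\sum_L|L|^\eta\le C|R|^{1/4+7\eta}\le C|R|^{7\eta}m(R).
\]

For each remaining scale $L$, the triple $(S,R,L)$ is a test, and no cell of $\Q_L$ belongs to $S$. We sum \eqref{eq:cell} over $\Q_L$. Lemma~\ref{le:reg}, Proposition~\ref{pr:sums}(i), Lemma~\ref{le:omega} and \eqref{eq:pi} give
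\[
\sum_{Q\in\Q_L}|\mathsf o_Q|^2\le C\nu^2\Lambda^2m(R)^2\le|L|^{16\eta}m(R)^2,
\]
where the last inequality holds because $|L|\le\ell$ is small. So \eqref{eq:G2} and \eqref{eq:G3} bound the sums of the $\mathsf e_Q$ and of the $\mathsf o_Q$. Hypothesis~\ref{hy}(c), Lemma~\ref{le:reg} and Proposition~\ref{pr:sums}(ii) give
\[
\Big|\sum_{Q\in\Q_L}\langle K,c_Q\rangle\Big|\le C\nu^2\Lambda\,\frac{\omega(R)}\mu\le C\nu^2\Lambda\,m(R).
\]
By \eqref{eq:pi}, the remainders add up to $O(\nu m(R))$. Thus the scale $L$ contributes at most $C|L|^{7\eta}m(R)$. Summing over $|L|\le|R|^{1+\eta}$, we find
\[
\Big|\int_{R\cap\D}f^S\xi^S\Big|\le C|R|^{6\eta}m(R).
\]

Up to a null set, every interval is a disjoint union of dyadic intervals with at most two of each length. Decomposing both sides of $R$ in this way extends the last bound to all rectangles in \eqref{eq:X}. Hence $X(\tau)\le C\ell^{5\eta}\le1/2$ for small $\ell$.

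\paragraph{Step 2: continuity.}
Fix a realisation in $\Omega_\ell$. There are finitely many chains, and the functions $f^S\xi^S$ are bounded. The part of $R$ in a vertical strip of width $h$ has area at most $|R|^{1/4+\eta}h^{3/4-\eta}$. Hence $0\le X(\tau)-X(\tau-h)\le C'h^{3/4-\eta}$, with a finite constant $C'$ that may depend on the realisation. So $X$ is continuous. Since $X(0)=0$, Step 1 implies $X(1)\le1/2$.

Taking $S=\emptyset$ gives $|\delta y(R)|\le m(R)$ whenever $|R|\le\ell$. A larger rectangle can be cut into at most $2|R|/\ell$ rectangles of area at most $\ell$. Thus $\|y-y_0\|_{1/4}\le2/\ell$ on $\Omega_\ell$. By Lemma~\ref{le:event},
\[
\PP(\|y-y_0\|_{1/4}>2/\ell)\le C_n\ell^n
\]
for all small $\ell$ and all $n$. This proves the theorem for $\gamma\le1/4$.

\paragraph{Step 3: higher exponents.}
Let $1/4<\gamma<H$, choose $0<\theta<H-\gamma$, and put $H'=1/4+\theta$. Write $\xi_L=\sum_{Q\in\Q_L}\xi_Q$ and $g_L=\I(\sigma(y)\xi_L)$.

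The noise $(\xi,|L|^{H'-H}\xi_L)$ is $H'$-admissible, uniformly in $L$. The pair $(y,|L|^{H'-H}g_L)$ solves an equation of the form \eqref{eq:int} driven by it. By Step 2, the $L^p$ norm of $\|g_L\|_{1/4}$ is at most $C|L|^{H-1/4-\theta}$. By Hypothesis~\ref{hy}(a) with a large exponent, the $L^p$ norm of $\|g_L\|_1\le C\sup|\xi_L|$ is at most $C|L|^{H-1-\theta}$. Interpolation bounds the $L^p$ norm of $\|g_L\|_\gamma$ by $C|L|^{H-\gamma-\theta}$. This is summable over $L$, and $y-y_0=\sum_Lg_L$. \qed

\subsection{Stability}

Because Theorem~\ref{th:apriori} holds for arbitrary systems, it also controls differences of solutions.

\begin{proposition}\label{pr:stab}
Let $\sigma\in C_b^6$ and $0<\kappa\le1/2$. Suppose that $(\xi,\bar\xi,(\xi-\bar\xi)/\kappa)$ is $H$-admissible with $1/4<H<1$. Let $y,\bar y$ solve \eqref{eq:int} with noises $\xi,\bar\xi$ and free waves $y_0,\bar y_0\in C^{1/4}$, where $\|y_0-\bar y_0\|_{C^{1/4}}\le\kappa$. Then
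\[
\PP\big(\|y-\bar y\|_\infty>\kappa^{1/2}\big)\le C_n|\log\kappa|^{-n}\qquad\text{for every }n .
\]
The constant depends only on $n$, $H$, the dimensions, the admissibility constants, and bounds for $\|\sigma\|_{C_b^6}$ and $\|\bar y_0\|_{C^{1/4}}$.
\end{proposition}

\begin{proof}
We may assume that $\kappa$ is small. Put $N=\lfloor\frac14\log_2(1/\kappa)\rfloor$ and $\kappa_j=2^j\kappa^{3/4}$ for $0\le j\le N$, so that $\kappa_N\le\kappa^{1/2}$. Let $\chi\in C_c^\infty$ be equal to one on the unit ball. Define $v_j$ by
\[
v_j=\frac{y_0-\bar y_0}{\kappa_j}+\I\Big(\chi(v_j)\frac{\sigma(\bar y+\kappa_jv_j)-\sigma(\bar y)}{\kappa_j}\,\xi+\frac\kappa{\kappa_j}\,\sigma(\bar y)\,\frac{\xi-\bar\xi}\kappa\Big).
\]
The system for $(\bar y,v_j)$ satisfies the assumptions of Theorem~\ref{th:apriori} uniformly in $j$ and $\kappa$. By Markov's inequality, outside an event of probability $C_nN^{-n}$ we have $\|v_j\|_{1/4}\le N^{1/4}/4$ for all $j$. Then $|\delta v_j(R)|\le1/4$ whenever $|R|\le1/N$.

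We show by induction that in this case $|y-\bar y|\le\kappa_j$ on $\{s\le j/N\}$. This is clear for $j=0$. Assume it for $j-1$. On $\{s\le(j-1)/N\}$, the field $(y-\bar y)/\kappa_j$ is bounded by $1/2$ and solves the equation for $v_j$. So it equals $v_j$ there. Across the next strip, $v_j$ changes by an increment of its data plus a rectangular increment of area at most $1/N$. Thus
\[
|v_j|\le\tfrac12+2\kappa^{1/4}+\tfrac14\le1\qquad\text{on }\{s\le j/N\}.
\]
On this region $\chi(v_j)=1$, so $\bar y+\kappa_jv_j$ solves the equation for $y$. By uniqueness it equals $y$, which completes the induction.
\end{proof}

\section{The fractional Brownian sheet}\label{sec:fbs}

\subsection{Decomposition into cells}

Choose $\theta>0$ such that $H=H_1\wedge H_2-3\theta>1/4$, and an integer $M>7/\theta$. Let $\psi$ be the $M$th derivative of a nonzero real function in $C_c^\infty(-1,1)$. For $a\in\R$ and $u>0$ define the \emph{atoms}
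\[
\psi^i_{a,u}(s)=k_i\,u^{H_i-2}\,\psi\Big(\frac{s-a}u\Big),\qquad i=1,2 .
\]
By Plancherel's theorem and scaling, $\iint|\int g\psi^i_{a,u}|^2\,da\,du$ is a positive multiple of $\int|\hat g(\zeta)|^2|\zeta|^{1-2H_i}d\zeta$. We choose $k_i$ so that it is the variance of $\int g\,dB$, where $B$ is a fractional Brownian motion with parameter $H_i$. We may then realise the noise as
\[
\partial_s\partial_tx=\int\psi^1_{a,u}(s)\,\psi^2_{b,v}(t)\,W(da\,du\,db\,dv),
\]
where $W$ is an $\R^{d'}$-valued white noise.

Let $\xi^{\eps,\lambda}$ be obtained by replacing each atom $\psi^i_{a,u}$ by $1_{\{u>\lambda\}}\,\varphi_\eps*\psi^i_{a,u}$. Here $\eps=0$ means that there is no mollification. In particular $\xi^{\eps,0}=\xi^\eps$.

\begin{lemma}\label{le:noise}
Let $0<\eps<1/64$, $\eps_1=\eps^{1+\theta}$ and $0<\lambda\le\eps_1$. Let $(\xi,\bar\xi)$ be one of the pairs
\[
\mathrm{(A)}\ \ (\xi^{0,\lambda},\xi^{0,\eps}),\qquad
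\mathrm{(B)}\ \ (\xi^{\eps,0},\xi^{0,\eps}),\qquad
\mathrm{(C)}\ \ (\xi^{0,\lambda},\xi^{\eps,\eps_1}).
\]
Then $(\xi,\bar\xi,\eps^{-\theta}(\xi-\bar\xi))$ is $H$-admissible, with constants independent of $\eps$ and $\lambda$. Moreover $\xi^{\eps,0}-\xi^{\eps,\eps_1}\to0$ in $L^p(\Omega;C(\square))$ for every $p<\infty$.
\end{lemma}

\begin{proof}
\emph{The cells.} In case (B) put $u^*=u\vee\eps$. In cases (A) and (C) put $u^*=\eps$ if $\eps_1<u\le\eps$, and $u^*=u$ otherwise. The two modified atoms with parameter $(a,u)$ are then supported in $[a-2u^*,a+2u^*]$.

Let $l(u)$ be the least power of two that is at least $8u^*$, replaced by $1$ if it exceeds $1$. If $l(u)=1$, assign $(a,u)$ to the block $[0,1]$. Otherwise assign it to the block of length $l(u)$ whose middle half contains $a$; this block contains the supports of both atoms. If there is no such block, the atoms vanish on $[0,1]$ and we discard them.

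Define the field of a cell by restricting the stochastic integral to the parameters assigned to its two sides. These fields are independent and centred Gaussian, and only finitely many scales occur. All atoms have integral zero, so Hypothesis~\ref{hy}(b) holds.

\emph{Covariances.} Summing over the cells of one scale restores the integration over all $a,b\in\R$. So the covariances and cross-covariances of $\xi$ and $\bar\xi$ at that scale have the form $c^1(s-s')c^2(t-t')\,\mathrm{Id}$. The Fourier transform of $c^i$ is an integral in $u$ of $|\hat\psi(u\zeta)|^2$ against a nonnegative weight, multiplied by a power of $\hat\varphi(\eps\zeta)$. It is even in $\zeta$, so $c^i$ is even. If $L_i<1$, then $c^i$ is supported in $[-L_i,L_i]$ and has integral zero. Hence $\int_0^{L_i}c^i=0$. Property (c) for the triple follows by linearity.

\emph{Sizes.} For a family $e=(e_{a,u})$ of modified atoms and a block length $l$, set
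\[
[e]_l^2=\int_{\{l(u)=l\}}\big(\|e_{0,u}\|_{L^2}^2+l^2\|\partial e_{0,u}\|_{L^2}^2\big)\,du .
\]
The supremum of a function $g$ on a cell is at most the average over the cell of
\[
|g|+L_1|\partial_sg|+L_2|\partial_tg|+L_1L_2|\partial_s\partial_tg|.
\]
Therefore the supremum of a cell field built from $e^1\otimes e^2$ has $L^p$ norm at most $C_p[e^1]_{L_1}[e^2]_{L_2}$.

For $k=0,1$ we have $\|\partial^k\psi^i_{0,u}\|_{L^2}^2\le Cu^{2H_i-3-2k}$. For $\varphi_\eps*\psi^i_{0,u}$ this bound improves by the factor $(1\wedge u/\eps)^{2M}$, as one sees by moving $M$ derivatives onto $\varphi_\eps$. For $\varphi_\eps*\psi^i_{0,u}-\psi^i_{0,u}$ it improves by the factor $(1\wedge\eps/u)^2$.

Let $e,\bar e$ be the two families of modified atoms in direction $i$. The parameters with $u=u^*$ satisfy $u>l/16$, so they contribute at most $Cl^{2H_i-2}$ to $[e]_l^2$ and $[\bar e]_l^2$. The other parameters occur only when $8\eps\le l<16\eps$. Among them, mollified atoms contribute at most $C\eps^{2H_i-2}$. Unmollified atoms vanish unless $u>\eps_1$, so they contribute at most
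\[
C\eps^2\int_{\eps_1}^\eps u^{2H_i-5}du\le C\eps^{2H_i-2-4\theta}.
\]
If $l\ge16\eps$, then every parameter has $u>\eps$, and $[e-\bar e]_l\le C\eps\,l^{H_i-2}$. In all cases,
\[
[e]_l+[\bar e]_l+\eps^{-\theta}[e-\bar e]_l\le C\,l^{H_i-1-3\theta}\le C\,l^{H-1}.
\]
Writing $e^1\otimes e^2-\bar e^1\otimes\bar e^2=(e^1-\bar e^1)\otimes e^2+\bar e^1\otimes(e^2-\bar e^2)$ gives property (a).

For the last assertion, use the same supremum bound on $\square$, with $l=1$ and with the integral taken over all $u$. The full mollified family has norm at most $C\eps^{-2}$. Its part with $u\le\eps_1$ has norm at most $C\eps_1^{-2}\eps^{M\theta}$. So $\xi^{\eps,0}-\xi^{\eps,\eps_1}$ has norm $O(\eps^{M\theta-6})=O(\eps)$ in $L^p(\Omega;C(\square))$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

We append a constant component to each noise and the column $\sigma_0$ to $\sigma$. Let $y^{\eps,\lambda}$ be the solution driven by $\xi^{\eps,\lambda}$.

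\paragraph{Step 1: convergence.}
Apply Proposition~\ref{pr:stab} to the pair (A), with $\kappa=\eps^\theta$. For small $\eps$ and $0<\lambda\le\eps_1$,
\[
\PP\big(\|y^{0,\lambda}-y^{0,\eps}\|_\infty>\eps^{\theta/2}\big)\le C_n|\log\eps|^{-n}.
\]
So $y^{0,\lambda}$ is Cauchy in probability in $C(\square)$ as $\lambda\to0$. Call its limit $y$; it does not involve $\varphi$. Letting $\lambda\to0$ and using the pair (B), we get
\[
\PP\big(\|y^\eps-y\|_\infty>2\eps^{\theta/2}\big)\le C_n|\log\eps|^{-n}.
\]
In particular $y$ is a measurable function of $x$, so the special realisation of the noise plays no further role. The Borel--Cantelli lemma gives the almost sure rate in (i).

Let $\gamma<\gamma'<H_1\wedge H_2$. The law of $y^\eps$ does not depend on $\theta$, so we may take $\theta$ small enough that $\gamma'<H$. Theorem~\ref{th:apriori} bounds all moments of $\|y^\eps-y_0\|_{\gamma'}$ uniformly for small $\eps$. By Fatou's lemma the same bounds hold for $y$. The inequality
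\[
\|g\|_\gamma\le(4\|g\|_\infty)^{1-\gamma/\gamma'}\|g\|_{\gamma'}^{\gamma/\gamma'}
\]
and uniform integrability complete the proof of (i).

\paragraph{Step 2: the equation and the dependence on the data.}
The pair
\[
\Big(y^{0,\lambda},\ \eps^{-\theta}\I\big(\sigma(y^{0,\lambda})(\xi^{0,\lambda}-\xi^{\eps,\eps_1})\big)\Big)
\]
solves a system of the form \eqref{eq:int}, driven by the admissible noise of case (C). Theorem~\ref{th:apriori} gives
\[
\E\big\|y^{0,\lambda}-y_0-\I(\sigma(y^{0,\lambda})\xi^{\eps,\eps_1})\big\|_\infty^p\le C\eps^{\theta p}.
\]
Let $\lambda\to0$ with $\eps$ fixed. By Fatou's lemma, the same bound holds with $y$ in place of $y^{0,\lambda}$. By the last assertion of Lemma~\ref{le:noise}, replacing $\xi^{\eps,\eps_1}$ by $\xi^\eps$ causes an error that tends to zero. This proves (ii).

For (iii), apply Proposition~\ref{pr:stab} with $\xi=\bar\xi=\xi^\eps$ and two different free waves, and let $\eps\to0$. This gives continuity in probability. The moment bounds upgrade it to continuity in $L^p$. \qed

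\subsection{Hurst parameters at most $1/4$}

The obstruction is the one found in \cite{CQ} for the L\'evy area.

\begin{proposition}\label{pr:quarter}
Let $H_1,H_2\in(0,1)$ with $H_1\le1/4$. Take $\D=\square$, $y_0=0$ and $\sigma_0=0$. There is $\sigma\in C_b^\infty$, with $d=d'=2$, for which $y^\eps(1,1)$ is not tight as $\eps\to0$.
\end{proposition}

\begin{proof}
Take $\sigma(y)=\mathrm{diag}(1,g(y^1))$, where $g\in C_b^\infty$ and $g(r)=r$ for $|r|\le1$. The first component of $y^\eps$ converges uniformly to $x^1$. Given $x^1$, the second component of $y^\eps(1,1)$ is a centred Gaussian variable. The event $\{\sup_\square|x^1|<1\}$ has positive probability. On this event, by Fatou's lemma, the lower limit of the conditional variance is at least a positive multiple of
\[
\mathscr V=\int_{\R^2}|\widehat{x^11_\square}(\zeta)|^2\,|\zeta_1|^{1-2H_1}|\zeta_2|^{1-2H_2}\,d\zeta .
\]
The expectation of $\mathscr V$ is a product of two positive one-dimensional factors. By the difference quotient formula for the $\dot H^{1/2-H_1}$ norm, the first factor is at least a positive multiple of
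\[
\int_0^1\!\!\int_0^1|s-s'|^{2H_1}|s-s'|^{2H_1-2}\,ds\,ds'=\infty .
\]
By the Gaussian zero--one law and Fernique's theorem \cite{Bog}, a measurable seminorm of a Gaussian field that is finite with positive probability has a finite second moment. Hence $\mathscr V=\infty$ almost surely, and the claim follows.
\end{proof}

\section{An exploding rough sheet}\label{sec:blow}

\begin{proof}[Proof of Theorem~\ref{th:blow}]
The sheet is supported on a staircase of boxes that accumulate at $(1,1)$. In each box it turns an incoming wave into a wave travelling in the other direction. The frequencies grow geometrically while the amplitude stays equal to one.

Choose an integer $n$ with $n(1-\alpha-\beta)>2$. For $k\ge1$ put $I_k=[1-2^{1-k},1-2^{-k}]$, $N_k=2^{nk}$, and
\[
u_k(s)=1_{I_k}(s)\sin(2\pi N_ks),\qquad v_k(s)=1_{I_k}(s)\big(\cos(6\pi N_ks)-1\big).
\]
These functions are Lipschitz. Since $4\sin^3\vartheta=3\sin\vartheta-\sin3\vartheta$,
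\[
J_k:=\int u_k^3\,dv_k=\tfrac{3\pi}4\,2^{-k}N_k .
\]
The function $h_k(s)=J_k^{-1}\int_0^su_k^3\,dv_k$ equals $0$ to the left of $I_k$ and $1$ to the right of $I_k$.

\emph{The solution.} Define
\[
x^1=\sum_k\frac{u_{k+1}(s)v_k(t)}{J_k},\qquad
x^2=\sum_k\frac{v_k(s)u_k(t)}{J_k},\qquad
x^3=\sum_k\frac{k\,v_k(s)u_k(t)}{J_k}.
\]
Take $y_0=(u_1(s),0,0)$ and $\sigma(y)=\mathrm{diag}(g(y^2),g(y^1),g(y^1))$, where $g\in C_b^\infty$ and $g(r)=r^3$ for $|r|\le1$. We claim that the solution on $\square\setminus\{(1,1)\}$ is
\[
y^1=u_1(s)+\sum_ku_{k+1}(s)h_k(t),\qquad
y^2=\sum_kh_k(s)u_k(t),\qquad
y^3=\sum_kk\,h_k(s)u_k(t).
\]
Indeed, $x^2$ and $x^3$ are supported on the boxes $I_k\times I_k$, where this formula gives $y^1=u_k(s)$. The sheet $x^1$ is supported on the boxes $I_{k+1}\times I_k$, where $y^2=u_k(t)$. The three equations then reduce to $h_k'=J_k^{-1}u_k^3v_k'$. For $z\neq(1,1)$, the rectangle $[0,z]$ meets only finitely many boxes, so this is the unique classical solution. On $I_{k+1}\times I_k$ we have $y^3=k\,u_k(t)$. Hence $y$ is unbounded near $(1,1)$.

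\emph{The iterated integrals.} Take the $a_j$ among the functions $N_k^{-\alpha}u_k$, $N_k^{-\alpha}v_k$, and the $b_j$ among $N_k^{-\beta}u_k$, $N_k^{-\beta}v_k$. The coefficients in the three series are then $O(k2^kN_k^{\alpha+\beta-1})$, which is summable.

It remains to prove \eqref{eq:iter}. The loop $(u,v)=(\sin\vartheta,\cos3\vartheta-1)$, $0\le\vartheta\le2\pi$, starts at the origin and satisfies
\[
\oint u\,dv=\oint u^2\,dv=\oint v^2\,du=0 .
\]
By the shuffle relations, all its iterated integrals of orders $1$, $2$ and $3$ vanish. Consider the path $N_k^{-\alpha}(u_k,v_k)$ on an interval $[s,s']$. By Chen's identity, deleting its complete loops does not change its iterated integrals up to order $3$. The remaining path has length at most
\[
CN_k^{-\alpha}\min(1,N_k|s'-s|)\le C|s'-s|^\alpha .
\]
This gives \eqref{eq:iter} for this path up to order $3$, uniformly in $k$.

Since $4\alpha>1$, Lyons' extension theorem \cite[Theorem 2.2.1]{Lyons} shows that these bounds imply the corresponding bounds at every order. The constants depend only on $\alpha$, the order, and the constants at the first three orders. Finally, the intervals $I_k$ have disjoint interiors. So an iterated integral involving several values of $k$ is either zero or a product of integrals that each involve a single value. This proves \eqref{eq:iter}. The same argument applies to the $b_j$.
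\end{proof}

\end{document}
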